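\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\title{Recognizing graphs and digraphs of cliquewidth at most six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Graphs of cliquewidth at most six can be recognized in almost linear time, and an optimal expression for such a graph can be found in polynomial time.
The polynomial-time algorithm also applies to directed graphs and to graphs with edge labels from a fixed finite set.
We further show that the graphs of cliquewidth at most six form a class definable in counting monadic second-order logic.
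\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and our results}

A $k$-expression builds a graph from single vertices with labels in $\{1,\ldots,k\}$.
It may form disjoint unions, insert all edges between two different labels, and replace one label by another.
The least $k$ that suffices for a graph is its \emph{cliquewidth}~\cite{cer,co}.
Courcelle, Makowsky, and Rotics showed that, for fixed $k$, every property definable in monadic second-order logic can be tested in linear time from a $k$-expression~\cite{cmr}.
One would therefore like to decide whether a graph has a $k$-expression, and to find one.

Fellows, Rosamond, Rotics, and Szeider proved that the decision problem is NP-complete when $k$ is part of the input, and they asked about fixed $k$~\cite{frrs}.
The graphs of cliquewidth at most two are the cographs~\cite{co}.
Corneil, Habib, Lanlignel, Reed, and Rotics gave a polynomial-time algorithm for $k=3$~\cite{chlrr}.
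Espelage, Gurski, and Wanke solved the problem for every fixed $k$ on inputs of bounded treewidth~\cite{egw}.
For unrestricted inputs, the survey of Dabrowski, Johnson, and Paulusma lists every value $k\geq4$ as open~\cite[Section~1.3]{djp}.
Very recently, Balab\'an showed that the problem is NP-complete for $k=92$~\cite{balaban}.
An efficient exact algorithm must therefore exploit that $k$ is small, unless $\mathrm P=\mathrm{NP}$.

Approximation is better understood.
Oum and Seymour introduced rankwidth to approximate cliquewidth with an exponential error~\cite{os}, and Korhonen and Soko\l owski obtained such an approximation in almost linear time~\cite{ks}.
A recent preprint gives a fixed-parameter $2$-approximation by computing module-width exactly~\cite{twoapprox}.

We solve the exact problem for six labels, by an argument that covers all smaller bounds as well.

\begin{theorem}\label{thm:main}
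For every $k\leq6$, one can decide in time $O(n^{1+o(1)}+m)$ whether a graph with $n$ vertices and $m$ edges has cliquewidth at most $k$.
If it does, a $k$-expression can be computed in polynomial time.
\end{theorem}

The proof does not require adjacency to be symmetric.
In an expression for a directed graph, an insertion adds all arcs from one label to another~\cite{co}.
If the edges carry labels of their own, the insertion also specifies an edge label.

\begin{theorem}\label{thm:directed}
Fix $k\leq6$ and a finite set of edge labels.
There is a polynomial-time algorithm that, given a directed or undirected graph with these edge labels, computes a $k$-expression for it or reports that none exists.
\end{theorem}

Both algorithms run a finite automaton on an approximate expression.
The automaton exists because the class in question is \emph{recognizable} in the algebraic sense.
Siebertz proved that recognizable classes of bounded cliquewidth are definable in counting monadic second-order logic (CMSO)~\cite{siebertz}, and this gives the following consequence.

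\begin{corollary}\label{cor:cmso}
For every $k\leq6$, some CMSO sentence over the adjacency relation holds in exactly the graphs of cliquewidth at most $k$.
\end{corollary}

\subsection{Sketch of the proof}

Consider a partition $(A,B)$ of the vertices with boundedly many different neighborhoods across it.
We show that a $k$-expression can be rearranged, without any additional label, so that it alternates between $A$ and $B$ only a bounded number of times (Theorem~\ref{thm:dealt}).
A finite description of the graph on $A$ then determines its effect on whether the cliquewidth is at most $k$.
Boja\'nczyk and Pilipczuk proved such a \emph{dealternation} statement for treewidth~\cite{bp}, and Korhonen and Soko\l owski proved one for rankwidth~\cite{ks}.

The difficulty for cliquewidth is that vertices of $A$ and $B$ can share a label.
Every insertion that uses this label then acts on both sides, and separating the sides may cost a label that we do not have.

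\paragraph{Stable segments.}
An expression with many alternations has a long path along which whole subexpressions are added one after another.
By Ramsey's theorem, some long segment of this path is stable.
Certain label classes persist throughout the segment, and every other class is soon merged into one of them.
We call the classes \emph{permanent} and \emph{temporary}, respectively.
In a stable segment, the neighbors of an added vertex on the opposite side are determined by its adjacency to the permanent classes.
Stable segments play the role of the idempotent products of Boja\'nczyk, Grohe, and Pilipczuk~\cite{bgp}, which Siebertz applied to products of whole blocks~\cite{siebertz}.

\paragraph{Critical steps.}
We merge temporary classes into permanent ones as early as possible.
If a temporary class meeting both sides still survives, we trace it back to a step of a special form, which we call \emph{critical} (Lemma~\ref{lem:origin}).
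Such a step creates a new class inside $A$, so the label of that class was free before the step.
Usually this free label lets us split the step into one step for $B$ and one for $A$ (Lemma~\ref{lem:split}).

\paragraph{Steps that use all six labels.}
Splitting can fail only if there are at least three permanent and three temporary classes.
With six labels, this determines the step almost completely.
We then modify several steps at once.
We remove the vertices of $B$ that they add, show that these vertices have only two different neighborhoods in the rest of the graph, and build them separately.
Finally, we find a node at which two labels were reserved for these vertices, and attach all of them there (Lemma~\ref{lem:gather}).

\paragraph{The remaining segments.}
Away from critical steps, each side can pause while it holds the fewest temporary labels and let the other side proceed (Lemma~\ref{lem:sort}).
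This is the idea behind the typical sequences of Bodlaender and Kloks~\cite{bk} and of Lagergren and Arnborg~\cite{la}.

\section{Preliminaries: graphs, expressions, and constructions}

We treat all kinds of graphs together.
Fix a finite set $\Gamma$ of edge labels with an involution $\gamma\mapsto\ol\gamma$, which we also apply to subsets of $\Gamma$.
A \emph{$\Gamma$-graph} $G$ has a finite nonempty vertex set $V$ and a set $\eps(u,v)\subseteq\Gamma$ for all $u,v\in V$, where $\eps(v,u)=\ol{\eps(u,v)}$ and $\eps(v,v)=\varnothing$.
Undirected graphs correspond to $|\Gamma|=1$.
Directed graphs correspond to two edge labels exchanged by the involution.
For nonempty sets $U,W\subseteq V$, put
\[
 \eps(U,W)=\bigcap_{u\in U,\ w\in W}\eps(u,w).
\]
In particular, $\eps(U,U)=\varnothing$.
A set $M$ is a \emph{module} if, for each $v\notin M$, the set $\eps(v,u)$ is the same for all $u\in M$.

In a $k$-expression for a $\Gamma$-graph, an insertion specifies vertex labels $i\neq j$ and some $\gamma\in\Gamma$.
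It adds $\gamma$ to $\eps(u,v)$ and $\ol\gamma$ to $\eps(v,u)$ whenever $u$ has label $i$ and $v$ has label $j$.

\subsection{Constructions}

We work with partitions instead of labels, in a variant of the derivations of Heule and Szeider~\cite{hs}.
The nonempty parts of a partition are its \emph{groups}.
We write $\Pi|X$ for the restriction of a partition $\Pi$ to $X$.
A partition \emph{refines} another, possibly of a larger set, if each of its groups lies in a group of the other.

A \emph{$k$-construction} of $G$ is a rooted binary tree with leaf set $V$, together with a partition $\Pi_t$ of the set $X_t$ of leaves below each node $t$.
Each $\Pi_t$ has at most $k$ groups, and whenever $t$ has children $t'$ and $t''$, the following conditions hold.
\begin{enumerate}[label=(C\arabic*)]
\item Both $\Pi_{t'}$ and $\Pi_{t''}$ refine $\Pi_t$.
\item If $u\in X_{t'}$ and $w\in X_{t''}$ lie in the groups $U$ and $W$ of $\Pi_t$, then $\eps(u,w)=\eps(U,W)$.
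\end{enumerate}
In (C2), only the inclusion $\eps(u,w)\subseteq\eps(U,W)$ ever needs to be checked.

\begin{lemma}\label{lem:equiv}
A $k$-expression and a $k$-construction can be converted into each other in polynomial time, in such a way that the unions of the expression correspond to the internal nodes of the construction.
\end{lemma}

The routine proof is in Appendix~\ref{app:equiv}.
We use three further observations.

First, let $P$ be a group of $\Pi_t$, or of $\Pi_{t^+}|X_t$ for the parent $t^+$ of $t$.
For $v\notin X_t$, the set $\eps(v,u)$ is the same for all $u\in P$.
This follows from (C2) at the least common ancestor of $t$ and $v$, and we call it \emph{homogeneity}.

Second, we can \emph{restrict} a construction to a nonempty set $S$.
We delete the other leaves, restrict all partitions, and replace each node that has lost a child by its remaining child.
This gives a $k$-construction of $G[S]$ whose root partition refines the old root partition.

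Third, let $M$ be a module and $v\in M$.
In a $k$-construction of $G-(M\setminus\{v\})$, we can \emph{substitute} a $k$-construction of $G[M]$ for the leaf $v$ and add $M$ to the group of $v$ at every higher node.
The result is a $k$-construction of $G$.

\subsection{Forks and switches}

Let $(A,B)$ be a partition of $V$ into two \emph{sides}.
Two vertices $u,u'$ have the same \emph{type} if they lie on the same side and $\eps(u,v)=\eps(u',v)$ for all $v$ on the other side.
A set is \emph{mixed} if it meets both sides, and a node $t$ is mixed if $X_t$ is.

A mixed node is a \emph{fork} if both its children are mixed, and a \emph{base} if neither is.
Every other mixed node is an \emph{$A$-node} or a \emph{$B$-node}, according to the side containing the leaves of its unmixed child.
A \emph{switch} is an $A$-node whose mixed child is a $B$-node, or vice versa.

\begin{theorem}\label{thm:dealt}
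For every $\Gamma$ and $\tau$, there is a computable number $N$ with the following property.
Let $k\leq6$, and let $(A,B)$ be a partition with at most $\tau$ types of a $\Gamma$-graph $G$.
Every $k$-construction of $G$ can be transformed in polynomial time into one with at most $N$ forks and switches in total.
\end{theorem}

We prove this in Sections~\ref{sec:stable} to~\ref{sec:sort}, where $G$, $(A,B)$, and $k\leq6$ are fixed.
The \emph{cost} of a construction is the pair consisting of its number of forks and its number of switches.
Costs are compared lexicographically.
All definitions and statements also apply with $A$ and $B$ exchanged.

\section{Stable segments}\label{sec:stable}

\subsection{Finding a stable segment}

A \emph{segment} is a path $t_0,\ldots,t_\ell$ of mixed nodes in which $t_i$ is the parent of $t_{i-1}$.
We write $X_i$ and $\Pi_i$ for the set and the partition at $t_i$, and put
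\[
 Y_j=X_j\setminus X_{j-1},\qquad \Sigma_i=\Pi_{i+1}|X_i.
\]
We call the node $t_j$ \emph{step $j$}.
Thus, step $j$ adds $Y_j$, and $\Sigma_i$ describes the labels on $X_i$ just before the next step.

A segment is \emph{stable of length $L$} if it comes with a set $Z\subseteq X_0$, a partition $F_1,\ldots,F_p$ of $X_\ell$, and \emph{checkpoints} $0=i_0<\cdots<i_L=\ell$ satisfying the following conditions.
Here $Z_x=Z\cap F_x$.
\begin{enumerate}[label=(S\arabic*)]
\item For every $i$, the partition $\Pi_i$ refines $\{F_1,\ldots,F_p\}$, and each $Z_x$ is a nonempty subset of one group $K_x^i$ of $\Pi_i$.
\item $\eps(Z_x,Z_y)=\eps(F_x,F_y)$ for all $x,y$.
\item Every type occurring in $F_x$ occurs in $Z_x$.
\item For $r<L$, the groups $K_1^{i_{r+1}},\ldots,K_p^{i_{r+1}}$ cover $X_{i_r}$.
\item Each node $t_{i_r}$ is a fork or a switch.
\end{enumerate}

\begin{lemma}\label{lem:ramsey}
If the number of forks and switches is large enough in terms of $\Gamma$, $\tau$, and $L$, then the construction has a stable segment of length $L$.
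\end{lemma}
\begin{proof}
The mixed nodes form a subtree that branches only at forks.
If each path from the root has at most $h$ forks and switches, their total number is at most $h2^h$.
Hence some path from the root has many of them.

For two such nodes $t,t'$ on this path, with $t$ below $t'$, consider $\Pi_{t'}|X_t$.
Color the pair by three numbers: the number of groups, the number of pairs of a group and a type occurring in it, and the sum of $|\eps(U,W)|$ over all pairs of groups.
By Ramsey's theorem, there are nodes $s_{-1},s_0,\ldots,s_{L+1}$, listed from bottom to top, all of whose pairs have the same color.
Let $p$ be its first entry.

Take the segment from $s_0$ to $s_L$ with checkpoints at $s_0,\ldots,s_L$.
Put $Z=X_{s_{-1}}$, and let $F_1,\ldots,F_p$ be the groups of $\Pi_{s_{L+1}}|X_{s_L}$.
Both $\Pi_{s_0}|Z$ and $\Pi_{s_{L+1}}|Z$ have $p$ groups, so both equal $\{Z_1,\ldots,Z_p\}$.
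This gives (S1).
Comparing the colors of $(s_{-1},s_{L+1})$ and $(s_L,s_{L+1})$ gives (S2) and (S3).
The partition $\Pi_{s_{r+1}}|X_{s_r}$ has only $p$ groups, which gives (S4).
\end{proof}

\subsection{Profiles and finished vertices}

Fix a stable segment.
The \emph{destination} $f(v)$ of $v\in X_\ell$ is the index $x$ with $v\in F_x$.
A group of $\Pi_i$ or $\Sigma_i$ is \emph{permanent} if it meets $Z$, and \emph{temporary} otherwise.
The vertices of $X_\ell\setminus X_0$ are \emph{new}.
For $i\geq i_1$, temporary groups contain only new vertices, by (S4).

For $v\notin X_0$ and destinations $x,y$, put
\[
 \pi_v(x)=\eps(\{v\},Z_x),\qquad c(x,y)=\eps(F_x,F_y).
\]
We call $\pi_v$ the \emph{profile} of $v$.
By homogeneity, $\pi_v(x)=\eps(v,u)$ for every $u\in Z_x$.
Note that $c(y,y)=\varnothing$, and that $\eps(K_x^i,K_y^i)=c(x,y)$ by (S2).
From (S3) we get
\begin{equation}\label{eq:cross}
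 \eps(v,u)=\pi_v(f(u))
 \qquad\text{if $v\notin X_0$ and $u\in X_\ell$ lie on opposite sides.}
\end{equation}
Applying this in both directions gives
\begin{equation}\label{eq:sym}
 \pi_v(f(u))=\ol{\pi_u(f(v))}
 \qquad\text{if $u,v$ are new and lie on opposite sides.}
\end{equation}
Condition (C2), applied to $v$ and a vertex of $Z_x$, gives
\begin{equation}\label{eq:join}
 \pi_v(x)=\eps(U,K_x^j)
 \qquad\text{if $v\in Y_j$ lies in the group $U$ of $\Pi_j$.}
\end{equation}
In particular, all vertices of $U\cap Y_j$ have the same profile.

A vertex $v\in X_i$ is \emph{finished at time $i$} if $\eps(w,v)=\pi_w(f(v))$ for every $w\notin X_i$.
In other words, no later vertex distinguishes $v$ from $Z_{f(v)}$.
By homogeneity, the vertices in a group of $\Pi_i$ or $\Sigma_i$ are either all finished or all unfinished at time $i$.
Permanent groups are finished.
Mixed groups are finished too, since for each $w$ we can apply~\eqref{eq:cross} to a member on the side opposite to $w$.

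We say that $A$ \emph{enters} the destination $y$ if $A\cap Y_j\cap K_y^j\neq\varnothing$ for some $j$.
This restricts every new vertex of the other side.

\begin{lemma}\label{lem:enter}
If $A$ enters $y$, then $\pi_b(y)=c(f(b),y)$ for every new vertex $b\in B$.
\end{lemma}
\begin{proof}
Let $a\in A\cap Y_j\cap K_y^j$.
By~\eqref{eq:join}, we have $\pi_a(f(b))=c(y,f(b))$.
Now apply~\eqref{eq:sym}.
\end{proof}

\subsection{Absorbing finished vertices}

Let $i_1\leq i\leq i_{L-1}$, and let $D\subseteq F_y$ consist of vertices from temporary groups of $\Pi_i$.
For $j\geq i$, let $\Pi_j^D$ arise from $\Pi_j$ by moving all vertices of $D$ into $K_y^j$.
This does not increase the number of groups, and $\Pi_\ell^D=\Pi_\ell$ by (S4).

The set $D$ is \emph{blocked by $A$} at time $i$ if $A$ enters $y$ and there are $d\in A\cap D$ and $e\in A\cap X_i$ such that
\[
 e\text{ is unfinished at time }i
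 \qquad\text{and}\qquad
 \pi_e(y)\not\subseteq\eps(e,d).
\]
An unfinished vertex is new, so $\pi_e$ is defined.
We call $D$ \emph{blocked} if it is blocked by one of the sides.
If $A$ enters $y$, then Lemma~\ref{lem:enter} shows that no subset of $F_y$ is blocked by $B$.
In that case no subset of $B\cap F_y$ is blocked at all.

\begin{lemma}\label{lem:absorb}
If $D$ is finished and not blocked at time $i$, then $\Pi_j^D$ satisfies \textup{(C2)} at step $j$ for every $j>i$.
\end{lemma}
\begin{proof}
Suppose that $v\in Y_j$ and $w\in X_{j-1}$ violate (C2).
If $w\in D$, then $\eps(v,w)=\pi_v(y)$, and we can replace $w$ by a vertex of $Z_y$.
So assume $w\notin D$.
Only $K_y^j$ has grown.
Hence the groups of $v$ and $w$ in $\Pi_j$ are $K_y^j$ and another group $U$, in some order, and there are
\[
 \gamma\in\eps(U,K_y^j),\quad e\in U\setminus D,\quad d\in D
 \qquad\text{with}\qquad\gamma\notin\eps(e,d).
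\]
Put $x=f(e)$.
Since $\gamma\notin c(x,y)$, the group $U$ is temporary.
Thus $e$ is new and $\gamma\in\pi_e(y)$.
As $d$ is finished at time $i$, we have $e\in X_i$.
By~\eqref{eq:cross}, the vertices $d$ and $e$ lie on the same side.

If $v\in U$, then $\gamma\in\pi_v(y)=\eps(v,d)$.
Applying (C2) for $\Pi_j$ to $v$ and $d$ would give $\gamma\in\eps(e,d)$.
Therefore $v\in K_y^j$, and~\eqref{eq:join} gives $\pi_v(x)=c(y,x)$.
This set omits $\ol\gamma$, whereas $\ol\gamma\in\eps(v,e)$.
So $e$ is unfinished at time $i$, and by~\eqref{eq:cross} it lies on the side of $v$.
That side enters $y$ and blocks $D$, a contradiction.
\end{proof}

Call the segment \emph{reduced} if, for $i_1\leq i\leq i_{L-1}$, every finished group of $\Pi_i$ that lies in a temporary group of $\Pi_{i+1}$ is blocked at time $i$.
If a group $D$ violates this, replace $\Pi_j$ by $\Pi_j^D$ for all $j>i$.
Condition (C1) is preserved, because $D$ is a group of $\Pi_i$ and misses all later sets $Y_j$.
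Condition (C2) is preserved by Lemma~\ref{lem:absorb}.
The tree is unchanged, the segment stays stable, and the total size of the permanent groups increases.
By repeating this operation, we may and do assume that the segment is reduced.

\section{Critical steps}\label{sec:critical}

\subsection{The origin of a mixed temporary group}

A step $j$ with $i_1<j\leq i_{L-1}$ is \emph{critical for $(A,x,y)$} if $A$ enters $y$ and $\Pi_j$ has
\begin{itemize}
\item a temporary group $E\subseteq A\cap Y_j\cap F_x$ containing a vertex $e$ with $\pi_e(y)\neq c(x,y)$, and
\item a mixed temporary group $R\subseteq F_y$ that meets $B\cap Y_j$.
\end{itemize}
A step is \emph{critical} if this holds for some side and some $x,y$.

\begin{lemma}\label{lem:origin}
Let $2\leq r\leq L-2$ and $i_r\leq i<i_{r+1}$.
If $\Sigma_i$ has a mixed temporary group, then some step $j$ with $i_{r-1}<j\leq i$ is critical.
\end{lemma}
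\begin{proof}
Let $P\subseteq F_y$ be that group.
It misses $X_{i_{r-1}}$ by (S4).
For $j\leq i$, every group of $\Pi_j$ that meets $P$ lies inside $P$.
If such a group is finished at time $j$, it is blocked, since the segment is reduced.

The groups of $\Pi_i$ inside $P$ are finished, because $P$ is mixed.
By symmetry, assume that one of them is blocked by $A$.
Then $A$ enters $y$, and no subset of $B\cap F_y$ is blocked.
Consequently,
\begin{equation}\label{eq:nofinish}
 \text{for $j\leq i$, no group of $\Pi_j$ inside $B\cap P$ is finished at time $j$.}
\end{equation}
In particular, $P$ contains a mixed group of $\Pi_i$.
Choose the least $j$ for which $P$ contains a mixed group $R$ of $\Pi_j$.
Then $j>i_{r-1}$.
Take $a\in A\cap R$ and $b\in B\cap R$.

Suppose that $b\in X_{j-1}$.
By the choice of $j$, its group in $\Pi_{j-1}$ lies inside $B\cap P$.
We show that $\eps(w,b)=\pi_w(y)$ for every $w\notin X_{j-1}$, which contradicts~\eqref{eq:nofinish}.
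For $w\notin X_j$ this holds because $R$ is finished, and for $w\in A$ it is~\eqref{eq:cross}.
For $w\in B\cap Y_j$, condition (C2) and Lemma~\ref{lem:enter} give
\[
 \eps(w,b)\subseteq\eps(w,a)=\pi_w(y)=c(f(w),y)\subseteq\eps(w,b).
\]
Hence $b\in Y_j$.

The group $R$ is finished, so it is blocked, necessarily by $A$.
Let $e$ and $d\in R$ witness this, and put $x=f(e)$.
Then $\pi_e(y)\neq c(x,y)$.
The group $E$ of $e$ in $\Pi_j$ is unfinished, so it is temporary and contained in $A$.
By~\eqref{eq:cross}, every $e'\in E$ satisfies $\eps(e',b)=\eps(e,b)=\pi_e(y)$.
If some $e'\in E$ belonged to $X_{j-1}$, then (C2) would give $\pi_e(y)=\eps(E,R)\subseteq\eps(e,d)$.
Thus $E\subseteq Y_j$, and step $j$ is critical.
\end{proof}

For a step $j$ critical for $(A,x,y)$, let $D_j$ consist of the vertices of $B\cap Y_j\cap F_y$ that lie in mixed temporary groups of $\Pi_j$.
This set is nonempty and finished at time $j$.

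\begin{lemma}\label{lem:critical}
Let step $j$ be critical for $(A,x,y)$, and let $d\in D_j$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every new vertex $v\in B$, we have $\pi_d(f(v))=c(y,f(v))$.
\item For every $v\in X_{j-1}$, we have $\eps(d,v)=\pi_d(f(v))$.
\item No new vertex of $B$ has destination $x$. In particular, $x\neq y$.
\item The side $B$ does not enter $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a\in A$ lie in the group of $d$ in $\Pi_j$.
For a new vertex $v\in B$, equation~\eqref{eq:cross} and Lemma~\ref{lem:enter} give
\[
 \pi_a(f(v))=\eps(a,v)=\ol{\pi_v(y)}=c(y,f(v)).
\]
By~\eqref{eq:join}, we have $c(y,f(v))\subseteq\pi_d(f(v))\subseteq\pi_a(f(v))$, which proves (i).

If this vertex $v$ lies in $X_{j-1}$, then (C2) gives $\eps(d,v)\subseteq\eps(a,v)$.
So $\eps(d,v)=c(y,f(v))$, as required in (ii).
For $v\in A$, assertion (ii) is~\eqref{eq:cross}.
For $v\in X_0$, it holds because $v$ is finished at time $j-1$.

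By~\eqref{eq:sym}, we have $\pi_d(x)=\ol{\pi_e(y)}\neq c(y,x)$, so (i) implies (iii).
Finally, (iv) follows from $\pi_e(y)\neq c(x,y)$ and Lemma~\ref{lem:enter} with the sides exchanged.
\end{proof}

\subsection{Splitting a simple step}

A step $j$ critical for $(A,x,y)$ is \emph{simple} if all mixed temporary groups of $\Pi_j$ lie in $F_y$ and all vertices of $D_j$ have the same profile.
In this case the label of $E$ can hold $D_j$ while we add the vertices of $B$ first.

\begin{lemma}\label{lem:split}
If some critical step is simple, then $G$ has a $k$-construction with fewer forks.
\end{lemma}
\begin{proof}
Let step $j$ be simple for $(A,x,y)$, and put $D=D_j$.
Restrict the subtree for $Y_j$ once to $B$ and once to $A$.
Replace step $j$ by two steps that add these subtrees in this order.
After the first step, the vertex set is $X'=X_{j-1}\cup(B\cap Y_j)$.
Its groups are $D$ and the nonempty sets $(U\cap X')\setminus D$ for $U\in\Pi_j$.
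There are at most $k$ groups, since $E\cap X'=\varnothing$.
At the second step use $\Pi_j^D$, and at each later step $i$ use $\Pi_i^D$.

Condition (C1) holds, because $U\cap B\cap Y_j$ is contained in $D$ or disjoint from $D$ for each $U\in\Pi_j$.
The set $D\subseteq B\cap F_y$ is not blocked, so Lemma~\ref{lem:absorb} gives (C2) at the later steps.
We check it at the two new ones.

\smallskip\noindent\emph{The first step.}
For a pair with no vertex in $D$, both groups have only become smaller.
Consider $d\in D$ and $v\in X_{j-1}$, so that $\eps(d,v)=\pi_d(f(v))$ by Lemma~\ref{lem:critical}(ii).
Let $d'\in D$, and let $v'$ lie in the new group of $v$.
If $v'\in X_{j-1}$, then $\eps(d',v')=\pi_d(f(v))$, since $d$ and $d'$ have the same profile.
Otherwise $v'$ is a new vertex of $B$, and Lemma~\ref{lem:critical}(i) gives $\pi_d(f(v))=c(y,f(v))\subseteq\eps(d',v')$.

\smallskip\noindent\emph{The second step.}
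For $U\in\Pi_j$, let $U^D$ be the corresponding group of $\Pi_j^D$.
We claim that
\begin{equation}\label{eq:move}
 \eps(U,W)\subseteq\eps(U^D,W^D)\qquad\text{for all }U,W\in\Pi_j.
\end{equation}
This is clear if neither group is $K_y^j$, or if both are permanent.
Otherwise, say that $W=K_y^j$ and $U$ is temporary.
For $u\in U^D$ and $d\in D$, we have $\eps(U,W)\subseteq\pi_u(y)\subseteq\eps(u,d)$.
The last inclusion follows from~\eqref{eq:cross} if $u\in A$, and from Lemma~\ref{lem:enter} if $u\in B$.

Let $a\in A\cap Y_j$.
By~\eqref{eq:move}, condition (C2) holds for $a$ and every vertex of $X_{j-1}$.
Now let $b\in B\cap Y_j$, and let $U_a,U_b$ be the groups of $a,b$ in $\Pi_j^D$.
If $U_b$ is permanent, then~\eqref{eq:cross} lets us replace $b$ by a vertex of $Z_{f(b)}$.
Otherwise $U_b$ is a temporary group of $\Pi_j$ contained in $B$, and there are three cases.
\begin{itemize}
\item If $U_a$ is permanent, then $\eps(b,a)=\eps(U_b,K_{f(a)}^j)$ by~\eqref{eq:cross} and~\eqref{eq:join}, and we apply~\eqref{eq:move}.
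\item If $U_a\subseteq F_y$, then $\eps(b,a)=\pi_b(y)=c(f(b),y)\subseteq\eps(U_b,U_a)$.
\item Otherwise $U_a$ is a temporary group contained in $A$. Two applications of~\eqref{eq:cross} show that $\eps$ is constant on $U_a\times U_b$.
\end{itemize}

The old step was a fork, since $Y_j$ is mixed.
The two new steps are not forks, and the subtrees they add contain none.
\end{proof}

\section{Critical steps that use all six labels}\label{sec:six}

We now use the bound $k\leq6$ to describe the critical steps that are not simple.

\begin{lemma}\label{lem:six}
Let step $j$ be critical for $(A,x,y)$ and not simple.
Then there are exactly three destinations $x,y,z$, and the temporary groups of $\Pi_j$ are $E$ and two mixed groups.
In particular, all of $B\cap X_j$ is finished at time $j$.
Moreover, one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item No new vertex has destination $z$. We have $D_j=B\cap Y_j$, and exactly two profiles occur in this set.
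\item Both sides have new vertices with destination $z$. The profile of a new vertex of $B$ depends only on its destination.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that a mixed temporary group $R'$ has a destination $z\neq y$.
By Lemma~\ref{lem:critical}(iii), the destinations $x,y,z$ are distinct.
Thus $K_x^j,K_y^j,K_z^j,E,R,R'$ are six different groups, and there are no others.
The groups $E,R,R'$ contain new vertices of $A$ with all three destinations.
Hence~\eqref{eq:sym} gives (b).

Otherwise there are $d,d'\in D_j$ and a destination $z$ with $\pi_d(z)\neq\pi_{d'}(z)$.
By~\eqref{eq:join}, these vertices lie in different mixed temporary groups.
No new vertex of $A$ has destination $z$, by~\eqref{eq:sym}.
No new vertex of $B$ does either, by Lemma~\ref{lem:critical}(i).
So $z\notin\{x,y\}$, and we have again found all six groups.
Every vertex of $B\cap Y_j$ has destination $y$, and none lies in $K_y^j$, by Lemma~\ref{lem:critical}(iv).
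Therefore $B\cap Y_j=D_j$.
Each of the two mixed groups contributes one profile, which gives (a).
\end{proof}

The \emph{kind} of a step $j$ critical for $(A,x,y)$ consists of this triple and the set of profiles occurring in $D_j$.
The number of kinds is bounded in terms of $\Gamma$.

\begin{lemma}\label{lem:gather}
Assume that neither side contains a module of $G$ with at least two vertices.
If three critical steps of the same kind are not simple, then $G$ has a $k$-construction with fewer forks.
\end{lemma}
\begin{proof}
Let $j_0<j_1<j_2$ be these steps, critical for $(A,x,y)$.
The same alternative of Lemma~\ref{lem:six} holds for all three.
We define a set $S\subseteq B$, split it into $S_1$ and $S_2$, and choose destinations $y_1,y_2$ with $S_\alpha\subseteq F_{y_\alpha}$.
\begin{enumerate}[label=(\alph*)]
\item Put $S=D_{j_1}\cup D_{j_2}$, split it according to its two profiles, and let $y_1=y_2=y$.
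\item Put $S=B\cap(X_{j_2}\setminus X_{j_0})$, split it according to destination, and let $y_1=y$ and $y_2=z$.
\end{enumerate}
In both cases the profile is constant on each $S_\alpha$.
Also $|S_1|\geq2$, since $S_1$ meets $Y_{j_1}$ and $Y_{j_2}$.
We will move all of $S$ into a single subtree.

\smallskip\noindent\emph{Building $S$ separately.}
The graph $G[S]$ has a $k$-construction $T_S$ in which every root group lies in $S_1$ or $S_2$.
In case (b), restrict the subtree at $t_{j_2}$ to $S$.
In case (a), restrict the subtrees for $Y_{j_1}$ and $Y_{j_2}$ to $B$.
By~\eqref{eq:join}, each of their root groups has a single profile.
There are no edges between $D_{j_1}$ and $D_{j_2}$, by Lemmas~\ref{lem:critical}(ii) and~\ref{lem:enter}.
So we may join the two subtrees under a root with partition $\{S_1,S_2\}$.

\smallskip\noindent\emph{The edges leaving $S$.}
We claim that every $s\in S$ satisfies
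\begin{align}
 \eps(s,v)&=\pi_s(f(v)) &&\text{for }v\in X_{j_2}\setminus S,\label{eq:inside}\\
 \eps(v,s)&=\pi_v(f(s)) &&\text{for }v\notin X_{j_2}.\label{eq:outside}
\end{align}
The second equation holds because $s$ is finished at time $j_2$.
For $v\in A$, the first is~\eqref{eq:cross}, so let $v\in B$.
In case (b), we have $v\in X_{j_0}$, and $v$ is finished at time $j_0$.
In case (a), let $s\in Y_j$, so that $v\notin Y_j$.
If $v\in X_{j-1}$, use Lemma~\ref{lem:critical}(ii).
Otherwise $v$ is new and has destination $y$.
Since $s$ is finished at time $j$, we get $\eps(v,s)=\pi_v(y)$.
Both $\pi_v(y)$ and $\pi_s(y)$ are empty by Lemma~\ref{lem:enter}, which proves the claim.
It follows that no vertex outside $S$ distinguishes two vertices of the same set $S_\alpha$.

Let $\{\alpha,\beta\}=\{1,2\}$.
Every new vertex $b\in B\cap F_{y_\alpha}$ has $\pi_b(y_\beta)=c(y_\alpha,y_\beta)$.
If $y_\beta=y$, this is Lemma~\ref{lem:enter}.
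Otherwise we are in case (b), the vertex $b$ has the same profile as the vertices of $D_{j_1}$, and Lemma~\ref{lem:critical}(i) applies.
We conclude that
\begin{equation}\label{eq:default}
 \eps(s,v)=c(y_\alpha,y_\beta)
 \qquad\text{for }s\in S_\alpha\text{ and }v\in F_{y_\beta}\setminus S.
\end{equation}
Indeed, for $v\in A\cup X_{j_2}$ we take $b=s$ and use~\eqref{eq:cross} or~\eqref{eq:inside}.
For any other $v$ we take $b=v$, exchange $\alpha$ and $\beta$, and use~\eqref{eq:outside}.

\smallskip\noindent\emph{Two labels reserved for $S$.}
Since $S_1$ is not a module, $\eps$ is not constant on $S_1\times S_2$.
Choose $b_1\in S_1$ and $b_2\in S_2$ with $\eps(b_1,b_2)\neq c(y_1,y_2)$, and let $t$ be their least common ancestor.
Then $X_t\subseteq X_{j_2}$.
At any node on the path from $t$ to $t_\ell$, the groups $U_1\ni b_1$ and $U_2\ni b_2$ lie in $F_{y_1}$ and $F_{y_2}$.
So~\eqref{eq:default} gives
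\begin{equation}\label{eq:pure}
 U_1\cup U_2\subseteq S
 \qquad\text{or}\qquad
 \eps(U_1,U_2)=c(y_1,y_2).
\end{equation}
At $t$ itself, (C2) gives $\eps(U_1,U_2)=\eps(b_1,b_2)\supsetneq c(y_1,y_2)$.
There, the two groups are distinct and contained in $S$.

\smallskip\noindent\emph{Attaching $S$.}
Give $t$ two new children: the root of $T_S$, and the root of the restriction of its old subtree to $X_t\setminus S$.
Delete $S$ from all subtrees hanging off the path from $t$ to $t_\ell$.
At each node on this path, replace every group $U$ by
\[
 U^*=(U\setminus S)\cup\bigcup_{\alpha:\ b_\alpha\in U}S_\alpha.
\]
Discard empty groups, and replace nodes with only one child by that child.
The number of groups does not increase, and (C1) holds.
The partition at $t_\ell$ is unchanged, because $S_\alpha\subseteq K_{y_\alpha}^\ell$ by (S4).

At $t$, the sets $S_1$ and $S_2$ are now groups.
Every other group is a subset of $X_{j_2}\setminus S$ with a single destination.
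Thus (C2) follows from~\eqref{eq:inside}.

At a higher node of the path, take $v$ below the child on the path and $w$ below the other child.
Then $w\notin S$.
If $v\in S_\alpha$, we may replace it by $b_\alpha$.
Let $U,W$ be the old groups of $v,w$, so that $\eps(v,w)=\eps(U,W)$.
If $U=W$, this set is empty and there is nothing to check.
Otherwise, we must show that $\eps(U,W)\subseteq\eps(v',w')$ for all $v'\in U^*$ and $w'\in W^*$.
If at most one of $v',w'$ lies in $S$, we replace it by the corresponding $b_\alpha$ and obtain a pair in $U\times W$.
If both lie in $S$, then $U$ and $W$ each contain one of $b_1,b_2$.
Since $w\in W\setminus S$, statement~\eqref{eq:pure} gives $\eps(U,W)=c(f(v'),f(w'))\subseteq\eps(v',w')$.
We have therefore obtained a $k$-construction.

\smallskip\noindent\emph{Counting forks.}
The set $X_0$ is mixed and disjoint from $S$, so all nodes above $t_0$ remain mixed.
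Only the steps $i$ with $Y_i\cap S\neq\varnothing$, and the subtrees they add, can gain or lose forks.
These steps included the two forks $j_1$ and $j_2$, and they all satisfy $Y_i\setminus S\subseteq A$.
After the modification, the only vertices of $B$ that they add form the single subtree $T_S$.
So the added subtrees contain no fork, and only the step whose subtree contains $T_S$ can be a fork.
\end{proof}

\section{Sorting the steps and completing the dealternation}\label{sec:sort}

\subsection{Segments without critical steps}

\begin{lemma}\label{lem:sort}
There is a constant $L_0$ with the following property.
If $r\geq1$, $r+L_0\leq L-1$, and no step $j$ with $i_r<j\leq i_{r+L_0}$ is critical, then $G$ has a $k$-construction of smaller cost.
\end{lemma}
\begin{proof}
For $i_{r+1}\leq i<i_{r+L_0}$, the partition $\Sigma_i$ has no mixed temporary group, by Lemma~\ref{lem:origin}.
Let $\alpha(i)$ and $\beta(i)$ count its temporary groups in $A$ and in $B$.
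Color each pair of checkpoints in this range by the minima of $\alpha$ and $\beta$ on the closed interval between them.
For large $L_0$, Ramsey's theorem gives checkpoints $q_0<\cdots<q_6$ all of whose pairs have the same color.
We can then choose $g\in[q_0,q_1]$ and $h\in[q_5,q_6]$ with
\[
 \beta(g)\leq\beta(j)\quad\text{and}\quad\alpha(h)\leq\alpha(j)
 \qquad\text{for all }g\leq j\leq h.
\]

Let $P\in\{\Pi_i,\Sigma_i\}$ and $Q\in\{\Pi_j,\Sigma_j\}$.
We define a partition $P\otimes Q$ of $(A\cap X_i)\cup(B\cap X_j)$.
For each destination, it has one group consisting of the $A$-part of the permanent group of $P$ and the $B$-part of the permanent group of $Q$.
Its other groups are the nonempty $A$-parts of the temporary groups of $P$ and the nonempty $B$-parts of the temporary groups of $Q$.

Replace the steps $g+1,\ldots,h$ by two phases.
In the first, add $A\cap Y_j$ with partition $\Pi_j\otimes\Sigma_g$, for $j=g+1,\ldots,h$.
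In the second, add $B\cap Y_j$ with partition $\Sigma_h\otimes\Pi_j$, for the same values of $j$.
Each set is built by restricting the old subtree for $Y_j$, and empty sets are skipped.
Since $\Sigma_g\otimes\Sigma_g=\Sigma_g$ and $\Sigma_h\otimes\Sigma_h=\Sigma_h$, condition (C1) holds throughout.
We verify the first phase, as the second is symmetric.

At least $\beta(j)\geq\beta(g)$ temporary groups of $\Pi_j$ lie in $B$.
Hence $\Pi_j\otimes\Sigma_g$ has at most as many groups as $\Pi_j$.
For a group $U$ of $\Pi_j$ that is permanent or meets $A$, let $\widehat U$ be the corresponding new group.
Then
\begin{equation}\label{eq:hybrid}
 \eps(U,K_y^j)\subseteq\eps(u,b)
 \qquad\text{for }u\in\widehat U\text{ and }b\in B\cap F_y.
\end{equation}
If $U$ is permanent, the left-hand side is $c(f(u),y)$.
Otherwise $u$ is a new vertex of $A$, and the left-hand side is contained in $\pi_u(y)=\eps(u,b)$.
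A group gains vertices only if it is permanent, and it gains only vertices of $B$.
So~\eqref{eq:hybrid} implies $\eps(U,W)\subseteq\eps(\widehat U,\widehat W)$ for any two such groups.

Let $a\in A\cap Y_j$ have old group $U$.
The last inclusion gives (C2) for $a$ and every earlier vertex of $A$.
For an earlier vertex $b\in B\cap F_y$, we have $\eps(a,b)=\eps(U,K_y^j)$ by~\eqref{eq:cross} and~\eqref{eq:join}.
The new group of $b$ is either $\widehat{K_y^j}$ or a subset of $B\cap F_y$, and (C2) follows in both cases.

The new steps are $A$-nodes followed by $B$-nodes.
If one of the replaced steps was a fork, the number of forks has decreased.
Otherwise that number is unchanged, and the steps $q_2,\ldots,q_5$ were switches by (S5).
Among the new steps and $t_{h+1}$ there are at most three switches.
No other node changes its status, so the cost has decreased.
\end{proof}

\subsection{Proof of the dealternation theorem}

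\begin{proof}[Proof of Theorem~\ref{thm:dealt}]
Suppose that one side contains a module $M$ with at least two vertices.
Delete all but one vertex of $M$, treat the smaller graph by induction, and substitute the restriction of the given construction to $M$.
The deletion creates no new type, and the substitution creates no fork or switch.
We may therefore assume that there is no such module.

Let $\kappa$ bound the number of kinds of critical steps, and put $L=(2\kappa+1)L_0+2$.
Choose $N$ for this $L$ by Lemma~\ref{lem:ramsey}.
A construction with more than $N$ forks and switches has a stable segment of length $L$, which we can make reduced without changing the cost.
If a critical step is simple, apply Lemma~\ref{lem:split}.
If none is simple and there are more than $2\kappa$ critical steps, apply Lemma~\ref{lem:gather}.
Otherwise, divide the steps between $i_1$ and $i_{L-1}$ into $2\kappa+1$ ranges, each spanning $L_0$ intervals between checkpoints.
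One range has no critical step, and Lemma~\ref{lem:sort} applies.

In every case the cost decreases.
On $n$ vertices it takes $O(n^2)$ values, which bounds the number of rounds.
We can find a stable segment by trying all tuples of $L+3$ nodes.
We can find a module inside a side by computing the smallest module containing each pair of vertices.
All other modifications are explicit, so the whole procedure takes polynomial time.
\end{proof}

\section{The finite automaton and the algorithms}

\subsection{Replacing one side of a cut}

Fix $k\leq6$ and a number $q$.
A \emph{colored graph} is a $\Gamma$-graph with vertex labels in $\{1,\ldots,q\}$.
We call these labels colors to distinguish them from the labels of a $k$-expression.
A \emph{context} $C$ is a $q$-expression with one hole, and $C[H]$ is the graph obtained by inserting the colored graph $H$.

\begin{lemma}\label{lem:index}
There is a decidable equivalence relation $\sim$ on colored graphs with finitely many classes and the following property.
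If $H\sim H'$ and $C$ is a context, then $C[H]$ has cliquewidth at most $k$ if and only if $C[H']$ does.
\end{lemma}
\begin{proof}
Take $N$ from Theorem~\ref{thm:dealt} for $\tau=q+2^{q|\Gamma|}$.
We describe parts of an expression by finite data, in the manner of the derivations of~\cite{bgp}.

A \emph{piece} is a $k$-expression with at most one hole.
Its \emph{interface} records whether it has a hole, how it changes the labels of vertices from the hole, and which edge labels it inserts between two such vertices, as a function of their initial labels.
Consider a list of pieces that together create each vertex of $H$ exactly once.
The \emph{cell} of a vertex $v$ records
\begin{itemize}
\item its color and the position of its piece in the list,
\item its label at the top of this piece, and
\item for each label $i$, the edge labels that the piece inserts between $v$ and a vertex entering from the hole with label $i$.
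\end{itemize}
A \emph{presentation} of $H$ is such a list of at most $3N+2$ pieces, together with a map $\Lambda$ from pairs of cells to subsets of $\Gamma$.
We require, for distinct $u,v$, that $\eps(u,v)$ consists of the value of $\Lambda$ on their cells and the edge labels inserted between them by their common piece, if they have one.
The \emph{template} of a presentation consists of the interfaces, the set of occupied cells, and $\Lambda$.

There are finitely many templates.
We can compute the set of all templates of $H$, since a sequence of unary operations has only finitely many possible effects.
For a set $J$ of insertions between colors, let $J(H)$ be the result of applying them to $H$.
Put $H\sim H'$ if $J(H)$ and $J(H')$ have the same set of templates for every $J$.

Suppose that $H\sim H'$ and that $C[H]$ has a $k$-expression.
Let $A=V(H)$, and let $B$ consist of the vertices created by $C$.
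The graph induced on $A$ is $J(H)$ for a set $J$ depending only on $C$.
For $a\in A$ and $b\in B$, the set $\eps(a,b)$ depends only on $b$ and the color of $a$.
Thus $(A,B)$ has at most $\tau$ types, and we may choose the expression with at most $N$ forks and switches.

If $B$ is empty, take the whole expression as one piece.
Otherwise, take one piece for the $A$-child of each base.
Take one further piece for each maximal path of $A$-nodes together with its unmixed subtrees, with the hole at the mixed child of its lowest node.
There are at most $N+1$ bases.
The lowest node of each path is a switch or the parent of a fork or base, so there are at most $2N+1$ paths.
These pieces create exactly the vertices of $A$.

Apart from the edges inserted between two vertices by their common piece, all edges are determined by the cells, the interfaces, and the expression outside the pieces.
This defines $\Lambda$ and gives a presentation of $J(H)$.
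Replace its pieces by those of a presentation of $J(H')$ with the same template.
The new expression produces $J(H')$ on $V(H')$ and the same graph as before on $B$.
Each vertex of $H'$ gets the same edges to $B$ as a vertex of $H$ with the same cell, and hence the same color.
So the expression defines $C[H']$.
\end{proof}

\subsection{The recognition algorithms}

\begin{lemma}\label{lem:compress}
Fix $\Gamma$, $q$, and $k\leq6$.
Given a $q$-expression for $G$, one can decide in time linear in its length whether $G$ has a $k$-expression.
If so, one can compute a $k$-expression in polynomial time.
\end{lemma}
\begin{proof}
Fix one representative of each class of $\sim$.
Process the expression from the leaves to the root.
At each node, apply its operation to the representatives obtained at its children, and replace the resulting graph $H$ by its representative $H'$.
Only finitely many graphs $H$ can occur, so a finite table describes these transitions.
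By Lemma~\ref{lem:index}, no replacement changes whether the whole expression defines a graph of cliquewidth at most $k$.
At the root, the graph has bounded size, and we test it directly.

To obtain an expression, start with one for this last graph and undo the replacements in reverse order.
To pass from $C[H']$ to $C[H]$, apply Theorem~\ref{thm:dealt} with $A=V(H')$ and exchange the pieces as in Lemma~\ref{lem:index}.
The required presentation can be found by exhaustive search, since $H$ has bounded size.
All intermediate graphs have linear size in the input, so this takes polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the algorithm of Korhonen and Soko\l owski~\cite[Theorem~1.1]{ks}.
For fixed $k$, it runs in time $O(n^{1+o(1)}+m)$ and either returns a $(2^{k+1}-1)$-expression or determines that the rankwidth exceeds $k$.
In the second case the cliquewidth exceeds $k$, since it is at least the rankwidth~\cite{os}.
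In the first case we apply Lemma~\ref{lem:compress} with $q=127$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
We view the input as a $\Gamma$-graph and add its vertices one at a time.
Suppose that we have a $k$-expression for the graph on the vertices preceding $v$.
Pair the label of each such vertex $u$ with $\eps(u,v)$, and add $v$ at the top with a fresh label.
This gives an expression with $k2^{|\Gamma|}+1$ labels, to which we apply Lemma~\ref{lem:compress}.
If the current graph has no $k$-expression, then neither does the input, since constructions can be restricted.
\end{proof}

\subsection{Definability in CMSO}

A class of graphs is \emph{recognizable} if, for every $q$, the colored graphs fall into finitely many equivalence classes such that exchanging equivalent graphs in any context preserves membership.
CMSO allows quantification over vertices and vertex sets, as well as tests of set sizes modulo fixed integers.

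\begin{proof}[Proof of Corollary~\ref{cor:cmso}]
Siebertz proved that a class of undirected graphs of bounded cliquewidth is recognizable exactly when it is CMSO-definable over the adjacency relation~\cite[Section~9.4]{siebertz}.
By Lemma~\ref{lem:index}, the class of graphs of cliquewidth at most $k$ is recognizable.
\end{proof}

\section{More than six labels}

Apart from the values of the constants, the bound $k\leq6$ enters only through Lemma~\ref{lem:six}.
With a seventh label, a critical step that is not simple may have a fourth permanent or a fourth temporary group.
The vertices that we want to move may then have three different neighborhoods outside their set, or may be unfinished.
The two labels found in Lemma~\ref{lem:gather} need not suffice to attach them.
We do not settle any case $k\geq7$ here.
The constants in our algorithms come from Ramsey's theorem and from the number of templates, and we have made no attempt to keep them small.

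\appendix
\section{Deferred proof}\label{app:equiv}

\begin{proof}[Proof of Lemma~\ref{lem:equiv}]
Given an expression, take the tree of its unions, and let $\Pi_t$ be the partition by labels immediately after the union at $t$.
Vertices with equal labels keep equal labels, which gives (C1).
If $u$ and $w$ first meet at $t$, every $\gamma\in\eps(u,w)$ is inserted above $t$.
That insertion acts on their whole groups, which gives (C2).

Conversely, take a construction.
We show by induction that, for every node $t$ and every labeling $\lambda\colon X_t\to\{1,\ldots,k\}$ that is constant on the groups of $\Pi_t$, some $k$-expression defines $G[X_t]$ with labeling $\lambda$.
This is clear at a leaf.
At an internal node, give the groups distinct labels as follows.
For each label used by $\lambda$, one group with this label keeps it.
The other groups receive labels not used by $\lambda$.
By (C1) and induction, we can build both children with the resulting labels, and we take their union.
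For all distinct groups $U,W$, insert every $\gamma\in\eps(U,W)$ between them.
This adds only correct edges, and by (C2) it adds all edges between the children.
Finally, change each label not used by $\lambda$ to the required one.
The recursion visits every node once.
\end{proof}

\begin{thebibliography}{99}

\bibitem{balaban}
J.~Balab\'an.
Clique-width is para-NP-complete.
arXiv:2612.33509, 2026.

\bibitem{bk}
H.~L.~Bodlaender and T.~Kloks.
Efficient and constructive algorithms for the pathwidth and treewidth of graphs.
\emph{J. Algorithms} 21 (1996), 358--402.

\bibitem{bgp}
M.~Boja\'nczyk, M.~Grohe, and M.~Pilipczuk.
Definable decompositions for graphs of bounded linear cliquewidth.
\emph{Log. Methods Comput. Sci.} 17(1), 2021.

\bibitem{bp}
M.~Boja\'nczyk and M.~Pilipczuk.
Optimizing tree decompositions in MSO.
\emph{Log. Methods Comput. Sci.} 18(1), 2022.

\bibitem{chlrr}
D.~G.~Corneil, M.~Habib, J.-M.~Lanlignel, B.~Reed, and U.~Rotics.
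Polynomial-time recognition of clique-width $\leq3$ graphs.
\emph{Discrete Appl. Math.} 160 (2012), 834--865.

\bibitem{cer}
B.~Courcelle, J.~Engelfriet, and G.~Rozenberg.
Handle-rewriting hypergraph grammars.
\emph{J. Comput. System Sci.} 46 (1993), 218--270.

\bibitem{cmr}
B.~Courcelle, J.~A.~Makowsky, and U.~Rotics.
Linear time solvable optimization problems on graphs of bounded clique-width.
\emph{Theory Comput. Syst.} 33 (2000), 125--150.

\bibitem{co}
B.~Courcelle and S.~Olariu.
Upper bounds to the clique width of graphs.
\emph{Discrete Appl. Math.} 101 (2000), 77--114.

\bibitem{djp}
K.~K.~Dabrowski, M.~Johnson, and D.~Paulusma.
Clique-width for hereditary graph classes.
In \emph{Surveys in Combinatorics 2019}. arXiv:1901.00335.

\bibitem{egw}
W.~Espelage, F.~Gurski, and E.~Wanke.
Deciding clique-width for graphs of bounded tree-width.
\emph{J. Graph Algorithms Appl.} 7 (2003), 141--180.

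\bibitem{frrs}
M.~R.~Fellows, F.~A.~Rosamond, U.~Rotics, and S.~Szeider.
Clique-width is NP-complete.
\emph{SIAM J. Discrete Math.} 23 (2009), 909--939.

\bibitem{hs}
M.~J.~H.~Heule and S.~Szeider.
A SAT approach to clique-width.
\emph{ACM Trans. Comput. Log.} 16(3), 2015. arXiv:1304.5498.

\bibitem{ks}
T.~Korhonen and M.~Soko\l owski.
Almost-linear time parameterized algorithm for rankwidth via dynamic rankwidth.
In \emph{STOC 2024}. arXiv:2402.12364.

\bibitem{la}
J.~Lagergren and S.~Arnborg.
Finding minimal forbidden minors using a finite congruence.
In \emph{ICALP 1991}, 532--543.

\bibitem{os}
S.~Oum and P.~Seymour.
Approximating clique-width and branch-width.
\emph{J. Combin. Theory Ser. B} 96 (2006), 514--528.

\bibitem{siebertz}
S.~Siebertz.
Definable decompositions for graphs of bounded cliquewidth.
arXiv:2611.36387, 2026.

\bibitem{twoapprox}
An FPT $2$-approximation algorithm for clique-width.
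Preprint, arXiv:2612.33245, 2026.

\end{thebibliography}
\end{document}
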